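\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jrit}{Jrit}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\Poly}{Poly}
\newcommand{\C}{\mathbb C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\vep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title{Topological Collet--Eckmann maps with non-empty Fatou set: density of hyperbolic maps and its rate}
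\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every topological Collet--Eckmann rational map with non-empty Fatou set is a Lebesgue density point of hyperbolic maps in the full space of rational maps of its degree. The proportion of non-hyperbolic maps in the ball of radius $r$ is at most a positive power of $r$. Nothing is assumed about critical recurrence, multiplicities, or the growth of derivatives along critical orbits. For Collet--Eckmann maps we give an explicit exponent for the proportion of nearby maps having a critical point that is not attracted to the original cycles. It is optimal for slowly recurrent maps and for maps with one critical point in the Julia set. In particular, the Mandelbrot set has area $r^{4+o(1)}$ in the disc of radius $r$ around a boundary point that is typical for harmonic measure.
\end{abstract}

\section{Introduction}

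A rational map is hyperbolic if each of its critical points converges to an attracting cycle. Fatou's conjecture asserts that these maps are dense in every degree $d\geq2$. The conjecture has a local and metric companion: given a non-hyperbolic map, how much of a small ball around it do the hyperbolic maps fill? We study this question for non-uniformly expanding maps whose Fatou set is not empty.

J.~Rivera-Letelier \cite{RL1} treated critically non-recurrent polynomials $z^d+c$, by means of a quantitative similarity between the Julia set and the connectedness locus $\MM_d$. M.~Aspenberg \cite{Asp} treated rational Misiurewicz maps. J.~Graczyk and G.~\'Swi\c{a}tek \cite{GSw2} showed that almost every point of $\partial\MM_d$, for harmonic measure, is a Lebesgue density point of $\C\setminus\MM_d$. The results closest to ours are due to M.~Aspenberg, M.~Bylund and W.~Cui. In \cite{ABC1} they prove that a slowly recurrent Collet--Eckmann map with non-empty Fatou set is a density point of hyperbolic maps among the maps with the same critical multiplicities. In \cite{ABC2} they remove slow recurrence in the unicritical family, note that their proof also covers rational maps with one critical point in the Julia set, and anticipate an extension to all Collet--Eckmann maps. These two theorems give no rate.

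We write $\JJ(f)$ for the Julia set of $f$, $\jrit(f)$ for the set of critical points in $\JJ(f)$, and $\ell_c$ for the local degree at $c$. In this section the metric is spherical.

\begin{Def}[Collet--Eckmann condition]
A non-hyperbolic rational map $f$ with no parabolic cycle is \emph{Collet--Eckmann} if there are $C,\gamma_0>0$ with $|Df^n(f(c))|\geq Ce^{\gamma_0n}$ for all $c\in\jrit(f)$ and $n\geq0$. Its \emph{recurrence exponent} is
\[
\alpha(f)=\max_{c\in\jrit(f)}\ \limsup_{n\to\infty}\ \frac{-\log\dist(f^{n+1}(c),\jrit(f))}{\max_{j\leq n}\log|Df^j(f(c))|}.
\]
\end{Def}

The denominator is comparable to $n$, so $\alpha(f)=0$ exactly when $f$ is \emph{slowly recurrent} in the sense of \cite{ABC1}. By the chain rule $\alpha(f)\le1$, and $\alpha(f)<1/(\ell-1)$ if all points of $\jrit(f)$ have the same local degree $\ell$.

\begin{Def}[Topological Collet--Eckmann condition]\label{TCE}
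A rational map $f$ is \emph{topological Collet--Eckmann (TCE)} if there are $M,P,R>0$ with the following property. For each $x\in\JJ(f)$ there are integers $0<n_1<n_2<\cdots$, $n_i\leq Pi$, such that for each $i$ the component of $f^{-(n_i-j)}(D(f^{n_i}(x),R))$ containing $f^j(x)$ contains a critical point for at most $M$ values of $j\in[0,n_i)$.
\end{Def}

Collet--Eckmann maps are TCE \cite{PR}, and the converse fails even for polynomials \cite{PRS}. A critical orbit of a TCE map may hit another critical point, or avoid all of them and still have lower Lyapunov exponent $-\infty$; see \cite[\S1.1]{PRL}. So TCE maps need not satisfy any summability condition.

Let $\RR_d$ and $\Poly_d$ be the spaces of rational maps and of polynomials of degree $d$. Let $\Lambda\subset\RR_d$ be the manifold of maps with the same critical multiplicities as $f$, denoted $\Lambda_{d,\overline{p'}}$ in \cite{ABC1}. The parameter space $X$ will be
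\[
\RR_d\ \text{ or }\ \Lambda,\qquad\text{or, if $f$ is a polynomial, also}\qquad \Poly_d\ \text{ or }\ \Lambda\cap\Poly_d .
\]
The attracting cycles of $f$ persist under perturbation. Let $\NN$ be the set of maps near $f$ having a critical point that is not attracted to one of these continued cycles. Every non-hyperbolic map near $f$ lies in $\NN$. With balls and Lebesgue measure taken in a chart of $X$, put
\[
\psi_X(r)=\frac{\Leb(\NN\cap B_X(f,r))}{\Leb(B_X(f,r))}.
\]
The statements below do not depend on the chart. They also hold in a local slice transverse to the conjugacy classes, since $\NN$ is locally invariant under conjugation.

\begin{Thm}\label{main1}
Let $f$ be a TCE rational map of degree $d\geq2$ with non-empty Fatou set, and let $X$ be any of the spaces above. There is $\kappa>0$ such that $\psi_X(r)\leq r^\kappa$ for all small $r$. In particular, $f$ is a Lebesgue density point of hyperbolic maps both in $\RR_d$ and in $\Lambda$.
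\end{Thm}

The second theorem makes the exponent explicit, and determines it in the settings of both \cite{ABC1} and \cite{ABC2}.

\begin{Thm}\label{main2}
Let $f$ be a Collet--Eckmann map with non-empty Fatou set. Let $X$ be $\Lambda$ or $\Lambda\cap\Poly_d$, or any of the four spaces if the points of $\jrit(f)$ are simple. Put $\ell=\max_{c\in\jrit(f)}\ell_c$ and
\[
\theta=\frac{2\ell}{(\ell-1)(1+\alpha(f))}-2 .
\]
Then $\psi_X(r)\leq r^{\theta-o(1)}$ as $r\to0$. Moreover:
\begin{itemize}
\item[(i)] if $f$ is slowly recurrent, then $\psi_X(r)=r^{2/(\ell-1)+o(1)}$;
\item[(ii)] if $\jrit(f)$ is a single point, then $\liminf_{r\to0}\log\psi_X(r)/\log r=\theta$.
\end{itemize}
\end{Thm}

\begin{Cor}\label{mandel}
If $f(z)=z^d+c$ is Collet--Eckmann, then
\[
\liminf_{r\to0}\frac{\log\Leb(\MM_d\cap D(c,r))}{\log r}=\frac{2d}{(d-1)(1+\alpha(f))}.
\]
For such $c$, one has $\Leb(\MM_d\cap D(c,r))=r^{2d/(d-1)+o(1)}$ if and only if $f$ is slowly recurrent. This asymptotic formula holds at almost every $c\in\partial\MM_d$ for harmonic measure.
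\end{Cor}

\begin{Rem}
The lower bounds come from maps with a new attracting cycle. They concern $\NN$, and are not lower bounds for the set of non-hyperbolic maps. Outside cases (i) and (ii) we do not determine the best exponent.
\end{Rem}

Theorem~\ref{main1} is proved without parameter exclusion. G.~Levin's transversality theorem \cite{Lev}, on which \cite{ABC1,ABC2} rely, requires summability. We replace it by Proposition~\ref{growth}: the running maximum of the \emph{parameter} derivatives of a critical orbit grows exponentially, whatever the phase derivatives do. So a ball of radius $r$ spreads out within $O(\log(1/r))$ iterates. Over such a time the critical orbit is close to a polynomial of bounded degree in the parameter, and this takes the place of distortion control. The use of Taylor polynomials to control iterates goes back to Y.~Yomdin \cite{Yom}. Theorem~\ref{main2} uses the bound periods and large deviations of M.~Benedicks and L.~Carleson \cite{BC}, with depths of returns measured in the manner of M.~Tsujii \cite{Tsu} and of B.~Gao and W.~Shen \cite{GaoShen}. The point there is to lose nothing in the exponent.

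\section{Preliminaries}

\subsection{The starting map}

From now on $f$ is TCE with non-empty Fatou set, $\JJ=\JJ(f)$ and $\jrit=\jrit(f)$. We write $x\lesssim y$ if $x\leq Cy$ for a constant $C$, and $x\sim y$ if $x\lesssim y\lesssim x$. A component of $f^{-n}(D)$ is a \emph{pull-back} of $D$ of order $n$. We use three known facts.

\begin{itemize}
\item[(F1)] There are $R_0,\chi>0$ such that every pull-back of order $n$ of a disc $D(x,2R_0)$, $x\in\JJ$, has diameter at most $e^{-\chi n}$ \cite{PRS}.
\item[(F2)] The upper box dimension of $\JJ$ is less than $2$ \cite{PR,PU}. Thus the area of the $s$-neighbourhood of $\JJ$ is at most a positive power of $s$, for small $s$.
\item[(F3)] If $c\in\jrit$, $n\geq1$, $s$ is small, and both $z$ and $f^n(z)$ lie in $D(c,s)$, then $n\gtrsim\log(1/s)$ \cite[Lemma~1]{Prz}.
\end{itemize}
By (F1),
\begin{equation}\label{near}
\dist(f^n(z),\JJ)<2R_0\quad\Longrightarrow\quad\dist(z,\JJ)\leq e^{-\chi n}.
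\end{equation}
This rules out parabolic basins and rotation domains, so the Fatou set consists of attracting basins.

We conjugate so that $\infty$ is an attracting periodic point, and use the Euclidean metric from here on. After decreasing $R_0$ and $\chi\leq1$, (F1) and \eqref{near} still hold, Definition~\ref{TCE} holds with $R=R_0$, and the $2R_0$-neighbourhood of $\JJ$ avoids the poles, the orbit of $\infty$, and the orbits of the critical points in the Fatou set. A critical point in a pull-back as in (F1) therefore belongs to $\jrit$.

Let $T$ be a high iterated preimage of a small trapping neighbourhood of the attracting cycles. Then $f(\overline T)\subset T$, and $K=\widehat\C\setminus T$ is a compact neighbourhood of $\JJ$ contained in the $R_0$-neighbourhood of $\JJ$. Let $K'$ be the closed $(3R_0/2)$-neighbourhood of $\JJ$.

Let $f_a$ be any holomorphic family with $f_0=f$, where $a$ lies in a small polydisc and $|a|$ is the maximum norm. Then $f_a(\overline T)\subset T$, and $f_a\in\NN$ if and only if some critical orbit of $f_a$ stays in $K$. Since $f_a(z)$ has bounded derivatives on $K'$, there is $\Gamma\geq1$, with $e^{-\Gamma}\leq R_0/2$, such that
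\begin{equation}\label{lip}
|f_b^n(z+w)-f_a^n(z)|\leq e^{\Gamma n}(|w|+|b-a|)
\end{equation}
whenever $z,\dots,f_a^{n-1}(z)\in K$ and $|w|+|b-a|\leq e^{-\Gamma(n+1)}$.

\begin{Lem}\label{holder}
There are $\beta\in(0,1)$ and, for small $r$, open sets $Z_r\subset\C$ of area at most $r^\beta$ such that $\overline{D}(z,r)\subset Z_r$ whenever $|a|\leq r$ and the $f_a$-orbit of $z$ stays in $K$.
\end{Lem}

\begin{proof}
Let $n=\lfloor\log(1/r)/(2\Gamma)\rfloor$. By \eqref{lip}, $f^n(z)$ is within $r^{1/2}$ of $K$. By \eqref{near}, $\dist(z,\JJ)\lesssim r^{\chi/(2\Gamma)}$. Take for $Z_r$ the $r^{\chi/(3\Gamma)}$-neighbourhood of $\JJ$ and use (F2).
\end{proof}

\subsection{Notation for Collet--Eckmann maps}\label{notation}

This subsection, Subsections~\ref{s:dist}--\ref{s:bound} and Section~\ref{s:ld} serve only Theorem~\ref{main2}, and assume its hypotheses. We may suppose $\theta>0$: otherwise the upper bound is trivial, and neither (i) nor (ii) applies. Note that $\theta\leq2$.

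Each $c\in\jrit$ continues on $X$ as a critical point $c(a)$ of local degree $\ell_c$, with value $v(a)$. Let $\rho(z)$ be the distance from $z$ to the set of these points. For $z$ near $c$,
\begin{equation}\label{local}
|f_a'(z)|\sim\rho(z)^{\ell_c-1},\qquad|f_a(z)-v(a)|\sim\rho(z)^{\ell_c}.
\end{equation}
For $z\in K$, as long as the right-hand side is small,
\begin{equation}\label{ratio}
\left|\frac{f_b'(z+w)}{f_a'(z)}-1\right|\lesssim\frac{|w|+|b-a|}{\rho(z)}.
\end{equation}
Given a small radius $r$, put $L=\log(1/r)$. For $c\in\jrit$ and a parameter $a$, put
\begin{gather*}
z_n=f_a^n(v(a)),\qquad D_n=|Df_a^n(z_0)|,\qquad\rho_n=\rho(z_n),\qquad A_n=D_n/\rho_n,\\
S_n=\frac1r+\sum_{j<n}A_j,\qquad q_n=\log\frac{S_{n+1}}{S_n}.
\end{gather*}
We call $q_n$ the \emph{depth} at time $n$. Fix $C_0\in(0,1)$ with $D_n(0)\geq2C_0e^{\gamma_0n}$ for all $c$ and $n$.

\begin{Def}
A parameter $a$ is \emph{$n$-good for $c$} if $z_0,\dots,z_{n-1}\in K$ and $D_j\geq C_0e^{\gamma j}$ for all $j\leq n$. A time $n$ is a \emph{return} if $z_n$ belongs to
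\[
U=\bigcup_{c\in\jrit}D(c(a),\delta_c),\qquad\delta_c=\delta^{1/\ell_c}.
\]
\end{Def}

The constants are chosen in the following order. Lemma~\ref{free} provides $\sigma\in(0,1)$, depending only on $f$. We fix a small $\vep\in(0,\theta/10)$ and put
\[
\gamma=\min\{\sigma,\sigma\gamma_0,\vep\gamma_0/2\},\qquad k_*=\lceil8/\beta\rceil,\qquad B=(2k_*+5)/\gamma .
\]
Then $\delta$ is taken small, and finally $r$. Implied constants may depend on $\vep$ but not on $\delta$ or $r$, while $C_\delta$ denotes positive constants that may depend on $\delta$. Orbits are followed up to time $N=\lfloor BL\rfloor$.

\section{Lemmas}

\subsection{Transversality}

Let $\Lambda_*$ be $\Lambda\cap\Poly_d$ if $f$ is a polynomial, and $\Lambda$ otherwise. For $c\in\jrit$, put $\xi_n(a)=f_a^n(c(a))$ on $\Lambda_*$, and $x_n=f^n(c)$.

A tangent vector to $\RR_d$ at $f$ is a holomorphic section $\dot f$ of the pull-back by $f$ of the tangent bundle of the sphere. It is tangent to $\Lambda$ if and only if, in local coordinates,
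\begin{equation}\label{tangent}
\dot f(z)-\dot f(c)=O(|z-c|^{\ell_c-1})\quad\text{at every critical point }c;
\end{equation}
see \cite[\S2]{LSS}. The same condition describes $\Lambda\cap\Poly_d$ inside $\Poly_d$, as one sees by factorising $f'$.

The first lemma turns a non-holomorphic perturbation into a holomorphic one. It is in the spirit of A.~Avila's infinitesimal deformations \cite{Avi}, and is dual to the arguments with quadratic differentials in \cite{Lev,LSS}.

\begin{Lem}\label{straight}
Let $u$ be a Lipschitz function supported in $K$, with $|u|\leq M$ and $|\bar\partial u|\leq M|f'|$, which satisfies \eqref{tangent} in place of $\dot f$. There is a tangent vector $\dot f$ to $\Lambda_*$, with $\|\dot f\|\lesssim M$, such that for all $c\in\jrit$ and $n\geq1$,
\[
\Big|d\xi_n(0)\dot f-\sum_{j=0}^{n-1}Df^{n-1-j}(x_{j+1})\,u(x_j)\Big|\lesssim M .
\]
\end{Lem}

\begin{proof}
Let $\nu=\bar\partial u/f'$ and $\mu=\sum_{j\geq0}(f^j)^*\nu$, where $f^*\nu=(\nu\circ f)\overline{f'}/f'$. The $j$-th term is bounded by $M$ and supported in $f^{-j}(K)\subset K$. This set has exponentially small area, by \eqref{near} and (F2). So $\|\mu\|_{L^p}\leq C_pM$ for all $p<\infty$, and $\mu=\nu+f^*\mu$.

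Let $V$ be the Cauchy transform of $\mu$. Then $\bar\partial V=\mu$, $|V|\lesssim M$, and $V$ is H\"older continuous with every exponent less than $1$. Outside $K$ it is holomorphic, and it is $O(1/z)$ at infinity. Regard $V$ as a vector field and put
\[
\dot f=u+V\circ f-f'V .
\]
Away from poles and critical points, $\bar\partial\dot f=f'(\nu+f^*\mu-\mu)=0$. The section $\dot f$ is continuous on the sphere, so it is holomorphic. Its supremum on $K$ is $\lesssim M$, and this is a norm on the finite-dimensional tangent space. The H\"older continuity of $V$ gives \eqref{tangent}. If $f$ is a polynomial, then $\dot f$ is entire and $O(z^{d-2})$, so it is tangent to $\Poly_d$.

Finally, $Y_n=d\xi_n(0)\dot f-V(x_n)$ satisfies $Y_{n+1}=f'(x_n)Y_n+u(x_n)$, and $f'(x_0)=0$. Hence $Y_n$ equals the sum in the statement.
\end{proof}

The difficulty in using the lemma is cancellation in the sum. We now choose $u$ so that a single term dominates.

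\begin{Prop}\label{growth}
There is $\gamma_1>0$ such that, for every $c\in\jrit$ and all large $n$, the differentials on $\Lambda_*$ satisfy
\begin{equation}\label{active}
\max_{j\leq n}\|d\xi_j(0)\|\geq e^{\gamma_1n}.
\end{equation}
\end{Prop}

\begin{proof}
Let $M,P$ be as in Definition~\ref{TCE}, with $M$ an integer. Let $\tau_0<1/(4P)$ be small and put $\tau_{i+1}=\tau_i^3$. Implied constants in this proof do not depend on $\tau_0$, and $n$ is large in terms of $\tau_0$.

\medskip
\noindent\emph{Step 1: many univalent pull-backs to one point.}
For $0\leq j<m$, let $W_j^m$ be the pull-back of $D(x_m,R_0)$ of order $m-j$ containing $x_j$. Say that $j$ is critical for $m$ if $W_j^m$ contains a critical point. The time $j=0$ is always critical. There are $\gtrsim n$ integers $m\in(n/(4P),n]$ with at most $M$ critical times. For each of them, one of the intervals $(\tau_{i+1}n,\tau_in]$, $0\leq i\leq M$, contains no number $m-j$ with $j$ critical. Keep $\gtrsim n$ values of $m$ sharing the same $i$, and put
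\[
\tau=\tau_i,\qquad g=\lfloor\tau^3n\rfloor,\qquad\omega=e^{-\Gamma(g+1)}.
\]

Call $j\in[0,n]$ \emph{deep} if $\dist(x_j,\jrit)<e^{-\chi\tau n/(4d)}$. By (F3) there is a constant $\lambda>0$ such that deep times near the same critical point are at least $\lambda\tau n$ apart. So there are $\lesssim1/\tau$ deep times.

Let $j(m)$ be the largest critical time for $m$ with $m-j(m)>\tau n$. By (F1), $x_{j(m)}$ is within $e^{-\chi\tau n}$ of $\jrit$, so $j(m)$ is deep. Hence $j(m)$ takes the same value $j_0$ for $\gtrsim\tau n$ of our integers $m$. Let $c'$ be the critical point near $x_{j_0}$, and let $y=x_{j_0+1}$.

For these $m$, no time in $(j_0,m-g)$ is critical, and $W_{m-g}^m\supset D(x_{m-g},\omega)$ by \eqref{lip}. Putting $k=m-g-j_0-1$, we obtain a set $\mathcal K\subset[\tau n/2,n-j_0-1]$ of $\gtrsim\tau n$ integers $k$ for which $D(f^k(y),\omega)$ pulls back univalently to $y$. By (F1) and Schwarz's lemma,
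\begin{equation}\label{schwarz}
|Df^k(y)|\geq\omega e^{\chi(k-k')}|Df^{k'}(y)|\qquad(k\in\mathcal K,\ 0\leq k'\leq k).
\end{equation}
Put $s_k=\omega/(8|Df^k(y)|)$, so that $s_k\leq e^{-\chi\tau n/2}$. By Koebe's one-quarter theorem the pull-back contains $D(y,2s_k)$. The first $k$ images of this disc have diameter at most $1$. Koebe's distortion theorem and Cauchy's estimate give, for $z\in D(y,s_k)$,
\begin{equation}\label{koebe}
|Df^k(z)|\gtrsim|Df^k(y)|,\qquad|Df^{k'}(z)|\leq1/s_k\quad(0\leq k'\leq k).
\end{equation}

\medskip
\noindent\emph{Step 2: choice of a scale.}
Select $\gtrsim\tau^{-2}$ elements of $\mathcal K$ with mutual distances at least $3\Gamma(g+1)/\chi$. For consecutive selected elements $k<k^+$, \eqref{schwarz} gives
\begin{equation}\label{gap}
s_{k^+}\leq\omega^2s_k,\qquad s_k|Df^{k^+}(y)|\geq\frac1{8\omega}.
\end{equation}
Fix a disc $O\subset K$ centred at $c'$ whose closure contains no other preimage of $f(c')$. Call $j\leq n$ a \emph{$k$-visit} if $x_j\in O$ and $x_{j+1}\in D(y,s_k)$. Then $|x_{j+1}-f(c')|\lesssim e^{-\chi\tau n/2}$, so every $k$-visit is a deep time near $c'$.

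There are $\lesssim1/\tau$ consecutive pairs with $k^+-k\geq\lambda\tau n$. There are also $\lesssim1/\tau$ pairs for which some $k$-visit is not a $k^+$-visit, because each deep time accounts for at most one pair. So, if $\tau_0$ is small, we can fix a pair such that $k^+-k<\lambda\tau n$ and every $k$-visit is a $k^+$-visit.

\medskip
\noindent\emph{Step 3: the perturbation.}
Let $j_1\leq j_0$ be the first $k$-visit, and let $n'=j_1+1+k^+\leq n$. Put
\[
u(z)=\max\{0,\ s_k-|f(z)-y|\}\quad(z\in O),
\]
and $u=0$ elsewhere. Lemma~\ref{straight} applies to $u$ with the bound $1$. In the sum for time $n'$, only $k$-visits contribute. As $j_1$ is a $k^+$-visit, its term has modulus $\gtrsim1/\omega$, by \eqref{koebe} and \eqref{gap}. A later visit $j$ has $j-j_1\geq\lambda\tau n>k^+-k$. Hence $n'-1-j\leq k$, and its term has modulus at most $1$ by \eqref{koebe}. Since $1/\omega\geq e^{\tau_{M+1}n}$, we get $\|d\xi_{n'}(0)\|\gtrsim e^{\tau_{M+1}n}$. Take $\gamma_1=\tau_{M+1}/2$.
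\end{proof}

\subsection{Polynomial approximation}

We use the Remez-type inequality of Yu.~Brudnyi and M.~Ganzburg \cite{BG} in the following form. If $q\ne0$ is a polynomial of degree at most $m$, then in the unit polydisc of $\C^k$,
\begin{equation}\label{remez}
\Leb\{|q|\leq s\sup|q|\}\leq C(k,m)\,s^{1/m}\qquad(s>0).
\end{equation}

\begin{Prop}\label{escape}
Let $f_a$ be any holomorphic family through $f$, and let $c(a)$ be holomorphic with $c(0)\in\JJ$. Suppose that $\xi_n(a)=f_a^n(c(a))$ satisfies \eqref{active} for some $\gamma_1>0$ and all large $n$. For each $p\in(0,1]$ there is $\kappa>0$ with the following property. If $r$ is small and $\Omega$ is a polydisc centred at $0$ with all radii in $[r,r^p]$, then
\[
\Leb\{a\in\Omega:\ \xi_n(a)\in K\text{ for all }n\}\leq r^\kappa\Leb(\Omega).
\]
\end{Prop}

\begin{proof}
Put $R=r^p$ and $\zeta=R^{\beta/8}$. Let $n$ be the first time with $\sup_\Omega|\xi_n-\xi_n(0)|\geq\zeta$. Before this time, Cauchy's estimate gives $\|d\xi_j(0)\|\lesssim1/r$. So by \eqref{active}, $n$ exists and $n\lesssim\log(1/r)$.

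Cut $[0,n]$ into blocks of length at most $\log(1/\zeta)/(4\Gamma)$. This can be done with at most $J$ blocks, where $J$ does not depend on $r$. For a block $[j,j+m]$, the function
\[
F(a,w)=f_a^m(\xi_j(0)+w)-\xi_{j+m}(0)
\]
is holomorphic and bounded by $1$ for $|a|,|w|\leq\zeta^{1/2}$, by \eqref{lip}. For $|a|,|w|\leq2\zeta$ it is therefore $\zeta^{-1}$-Lipschitz in $w$, and within $O(\zeta^{E/2})$ of its Taylor polynomial of degree $E$. The same approximation holds for $c(a)-c(0)$.

Fix $E$ with $E/2-J>8/\beta$, and compose the Taylor polynomials. At the start of each block the true value of $w$ has modulus less than $\zeta$. By induction the accumulated error is $O(\zeta^{E/2-J})$, so the approximate value stays in $|w|\leq2\zeta$. We obtain a polynomial $\Pi$, of degree at most $E'=E^{J+1}$, with
\[
|\Pi-\xi_n|\leq R\quad\text{on }\Omega .
\]
If the orbit of $c(a)$ stays in $K$, then $\Pi(a)\in Z_R$ by Lemma~\ref{holder}.

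Rescale $\Omega$ to the unit polydisc. As $\sup|\Pi-\Pi(0)|\geq\zeta/2$, some partial derivative has $\sup|\partial_i\Pi|\gtrsim\zeta$. By \eqref{remez}, the set where $|\partial_i\Pi|\leq\zeta^2$ has measure $\lesssim\zeta^{1/E'}$. On a complex line parallel to the $i$-th axis, $\Pi$ is constant or at most $E'$-to-one. So the area formula and Fubini's theorem give
\[
\Leb\{|\partial_i\Pi|>\zeta^2,\ \Pi\in Z_R\}\lesssim\zeta^{-4}R^\beta=\zeta^4 .
\]
Both bounds are positive powers of $r$.
\end{proof}

\subsection{Distortion}\label{s:dist}

Now let $f$ be Collet--Eckmann, with the notation of Subsection~\ref{notation}. For $c\in\jrit$ the linear form
\[
\dot f\longmapsto\lim_{n\to\infty}\frac{dz_n(0)\dot f}{Df^n(f(c))}=\sum_{j\geq0}\frac{\dot f(f^j(c))}{Df^j(f(c))}
\]
is not zero. This is a case of Levin's theorem \cite{Lev}, and it also follows from Lemma~\ref{straight}. Indeed, let $0\leq u\leq1$ be smooth, equal to $1$ near $c$, and supported in a small disc. The form takes the value $1+\sum_{j\geq1}u(f^j(c))/Df^j(f(c))$ on the corresponding vector, and this tends to $1$ as the disc shrinks. We choose coordinates $a=(t,a')$ on $X$, $t\in\C$, such that for every $c\in\jrit$ the value $\LL_c$ of the form on $\partial_t$ is not zero.

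\begin{Lem}\label{distortion}
Let $a$ be $n$-good for $c$. Let $x$ be a point and $b$ a parameter, put $h=|x-z_0|+|b-a|$, and suppose that $h\sum_{j<n}A_j\leq\eta$ with $\eta$ small. Then, with constants independent of $\eta$,
\[
|f_b^j(x)-z_j|\lesssim hD_j,\qquad Df_b^j(x)=(1+O(\eta))Df_a^j(z_0)\qquad(j\leq n).
\]
For $j<n$, the distance from $f_b^j(x)$ to $\{c'(b):c'\in\jrit\}$ is $(1+O(\eta))\rho_j$. If $x=v(b)$, then
\begin{equation}\label{transv}
\partial_tz_n(b)=(\LL_c+O(\eta)+o(1))\,Df_a^n(z_0),
\end{equation}
where $o(1)$ tends to zero as $n\to\infty$ and $b\to0$.
\end{Lem}

\begin{proof}
Let $u_j=|f_b^j(x)-z_j|/D_j$. While $u_jA_j$ is small, \eqref{ratio} gives
\[
u_{j+1}\leq u_j(1+Cu_jA_j)+Ch/D_{j+1}.
\]
The sum of the $1/D_j$ is bounded, so $u_j\lesssim h$ by induction if $\eta$ is small. Hence $(|f_b^j(x)-z_j|+|b-a|)/\rho_j\lesssim hA_j$. This gives the claim on distances and, by \eqref{ratio}, the claim on derivatives. Finally,
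\[
\frac{\partial_tz_n(b)}{Df_b^n(v(b))}=\sum_{j=0}^n\frac{(\partial_tf_b)(f_b^j(c(b)))}{Df_b^j(v(b))}.
\]
The terms are $O(e^{-\gamma j})$ and continuous at $b=0$, which proves \eqref{transv}.
\end{proof}

From now on $\eta$ is a fixed small constant, chosen before $\delta$. Put
\[
\Delta=r^{-(1-\vep)/(1+\alpha)},\qquad\alpha=\alpha(f),
\]
and let $n_0=n_0(c)$ be the first time with $D_{n_0}(0)\geq\Delta$. Then $D_{n_0}(0)\sim\Delta$ and $L\lesssim n_0\leq2L/\gamma_0$. In particular $\gamma n_0\leq\vep L$. By the definition of $\alpha$,
\[
\sum_{j\leq n_0}A_j(0)\lesssim L\Delta^{1+\alpha+\vep/4}=o(1/r).
\]
Apply Lemma~\ref{distortion} at the parameter $0$. It shows that every $a$ with $|a|\leq3r$ is $n_0$-good, with
\begin{equation}\label{start}
D_j\geq C_0e^{\gamma_0j}\ \ (j\leq n_0),\qquad D_{n_0}\sim\Delta,\qquad S_{n_0}=\frac{1+o(1)}r .
\end{equation}

\subsection{Expansion during free periods}

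Since $1\lesssim D_{j+1}(0)\lesssim e^{\Gamma j}\rho_j(0)$, we have
\begin{equation}\label{rec}
\rho_j(0)\gtrsim e^{-\Gamma j}.
\end{equation}
Together with \eqref{lip}, this shows that for small $\delta$ and $|a|\leq\delta$,
\begin{equation}\label{spacing}
\text{two visits of an $f_a$-orbit to $U$ are $\gtrsim\log(1/\delta)$ iterates apart.}
\end{equation}
The next lemma is a form of the backward contraction of \cite{RL2}; compare the outside expansion lemma of \cite{ABC1}.

\begin{Lem}\label{free}
There is $\sigma\in(0,1)$ such that the following holds if $\delta$ is small and $a$ is small in terms of $\delta$. If $m\geq1$ and $x,\dots,f_a^{m-1}(x)\in K\setminus U$, then
\begin{equation}\label{free1}
|Df_a^m(x)|\geq C_\delta e^{2\sigma m}.
\end{equation}
If also $|f_a^m(x)-c(a)|\leq\delta_c$ for some $c\in\jrit$, then
\begin{equation}\label{free2}
\rho(x)|Df_a^m(x)|\geq\delta^{-\sigma}\delta_c\,e^{\sigma m}.
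\end{equation}
\end{Lem}

\begin{proof}
First let $a=0$. To leave room for perturbation, assume only that $x,\dots,f^{m-1}(x)$ lie in $K'$ and outside the discs $D(c',\delta_{c'}/2)$, $c'\in\jrit$. A pull-back along this orbit of diameter less than $\delta$ contains no critical point. By (F1) this covers all orders greater than $k_0=\log(1/\delta)/\chi$. So a disc around $f^{m-1}(x)$, of a radius depending only on $\delta$, pulls back univalently to $x$. By (F1) and Schwarz's lemma, $|Df^m(x)|\geq C_\delta e^{\chi m}$.

Suppose also that $|f^m(x)-c|\leq2\delta_c$. Fix $0<s<\min\{1/(6d),\gamma_0/(6d^2\Gamma)\}$. By (F3), the disc $D(c,\delta^{1/(4d)})$ contains a bounded number of the points $f^{k+1}(c')$ with $c'\in\jrit$ and $0\le k\leq k_0$. Hence there is $R\sim\delta^{-3s}\delta_c$ such that none of them lies in the annulus $R\leq|z-c|<2R$. Note that $R\lesssim\delta^{1/(2d)}$. By (F1), all pull-backs of $D(c,2R)$ are uniformly small when $\delta$ is small.

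We claim that $D(c,2R)$ pulls back univalently to $x$. If not, let $k+1\leq m$ be the least order at which the pull-back contains a critical point $c'$, and put $v'=f(c')$. Then $k\leq k_0$, so $f^k(v')\in D(c,R)$. By \eqref{local} and Koebe's theorem,
\[
\delta\lesssim|f^{m-k}(x)-v'|\lesssim\frac R{|Df^k(v')|}\lesssim\frac{R^{\ell_c}}{|Df^{k+1}(v')|}\lesssim\delta^{1-3sd}e^{-\gamma_0k}.
\]
But \eqref{rec} gives $e^{-\Gamma k}\lesssim\delta^{1/(2d)}$. For small $\delta$ this contradicts the choice of $s$, and the claim follows.

Koebe's one-quarter theorem now gives $\rho(x)|Df^m(x)|\geq R/4$, and (F1) gives $\rho(x)|Df^m(x)|\geq\delta Re^{\chi m}$. The geometric mean with weights $1-s$ and $s$ yields
\[
\rho(x)|Df^m(x)|\gtrsim\delta^{-2s}\delta_ce^{s\chi m}.
\]

Put $\sigma=s\chi$, so that $2\sigma<\chi$. Choose a block length $m_1$ with $C_\delta e^{\chi m_1}\geq2e^{2\sigma m_1}$. Continuity in $a$, applied to each block, gives \eqref{free1}. For $m$ large in terms of $\delta$, \eqref{free2} follows from \eqref{free1}. For the remaining $m$ it follows by continuity from the case $a=0$.
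\end{proof}

\subsection{Expansion during bound periods}\label{s:bound}

Let $|a|\leq2r$. The quantity that we follow from one return to another is
\[
\Phi_\nu=D_{\nu+1}\Big(\frac{A_\nu}{S_{\nu+1}}\Big)^{\ell-1}\leq D_{\nu+1}.
\]
The induction hypothesis is
\begin{itemize}
\item[$(\mathrm H_n)$] for every $c\in\jrit$ and every $j\leq n$ with $z_0,\dots,z_{j-1}\in K$, the parameter $a$ is $j$-good for $c$.
\end{itemize}

\begin{Lem}\label{step}
Assume $(\mathrm H_n)$. Let $c\in\jrit$ have $z_n\in K$ and $\rho_n>0$, and let $\nu\in[n_0,n]$ be a return. Then either $D_{n+1}\geq C_\delta e^{\gamma(n-\nu)}D_{\nu+1}$, or there is a return $\nu^+=\nu+m\in(\nu,n]$ with
\begin{equation}\label{stepineq}
\Phi_{\nu^+}\gtrsim m^{-2\ell-1}e^{\gamma m}e^{-(\ell-1)q_{\nu^+}}\Phi_\nu .
\end{equation}
\end{Lem}

\begin{proof}
Let $c'$ be the critical point near $z_\nu$, and mark the quantities along its orbit with primes. By \eqref{local},
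\[
w:=|z_{\nu+1}-z_0'|\sim D_{\nu+1}/A_\nu,\qquad w\lesssim\delta .
\]
The length of the bound period is the least $p\geq0$ such that
\[
\text{(a) }\ wA_p'\geq\frac\eta{2(p+1)^2},\qquad\text{or (b) }\ z_p'\notin K,\qquad\text{or (c) }\ p=n-\nu .
\]
Put $\mu=\nu+1+p$ and $Y=wD_p'$. The parameter is $p$-good for $c'$, and $w\sum_{j<p}A_j'\leq\eta$. In particular $Y\lesssim1$. Lemma~\ref{distortion}, with $b=a$ and $x=z_{\nu+1}$, gives
\begin{equation}\label{bind}
D_\mu\sim D_{\nu+1}D_p'\sim A_\nu Y,\qquad|z_\mu-z_p'|\lesssim Y,\qquad\sum_{\nu\leq j<\mu}A_j\lesssim A_\nu .
\end{equation}
If there is no return in $[\mu,n]$, the first alternative follows from \eqref{bind} and \eqref{free1}.

Otherwise let $\nu^+$ be the first such return, so that $m\geq p+1$. Then (a) holds. Indeed, (c) fails, and if (b) held without (a), then $z_\mu$ would be $O(\eta)$-close to $T$. This would force $z_\mu\notin U$ and $z_{\mu+1}\in T$, leaving no further return. From (a) and \eqref{bind},
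\begin{equation}\label{end}
\rho_\mu\lesssim m^2Y,\qquad A_\nu\lesssim m^2A_\mu .
\end{equation}
Put $G=A_{\nu^+}^{-1}\sum_{\nu\leq j<\nu^+}A_j$, and let $c''$ be the critical point near $z_{\nu^+}$, of local degree $\ell''\leq\ell$. We show that
\begin{equation}\label{core}
D_{\nu^++1}\gtrsim m^{-3}e^{\gamma m}(G/m^2)^{\ell-1}D_{\nu+1}.
\end{equation}

\medskip
\noindent\emph{Case 1: $\nu^+=\mu$.}
Here $m=p+1$, and $G\lesssim\rho_\mu/Y$ by \eqref{bind}. We claim that $D_p'(m^2Y)^{\ell''-1}\gtrsim e^{\gamma m}$. If $z_p'\in K$, the left-hand side is $\gtrsim D_{p+1}'$, because $|z_p'-c''(a)|\lesssim m^2Y$, and $(\mathrm H_n)$ applies. If $z_p'\notin K$, then $Y\gtrsim|z_\mu-z_p'|\gtrsim1$, and $D_p'\gtrsim e^{\gamma m}$ suffices. Therefore
\[
D_{\mu+1}\sim D_{\nu+1}D_p'\rho_\mu^{\ell''-1}\gtrsim D_{\nu+1}e^{\gamma m}\Big(\frac{\rho_\mu}{m^2Y}\Big)^{\ell''-1}.
\]
The last fraction is bounded by \eqref{end}, so we may replace $\ell''$ by $\ell$. This gives \eqref{core}.

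\medskip
\noindent\emph{Case 2: $\nu^+>\mu$.}
By \eqref{free2},
\[
D_{\nu^+}\geq\delta^{-\sigma}\delta_{c''}e^{\sigma(\nu^+-j)}A_j\qquad(\mu\leq j<\nu^+).
\]
Summing the resulting bounds for $A_j$, and using \eqref{bind} and \eqref{end}, we get $G\lesssim m^2\rho_{\nu^+}/\delta_{c''}$. Now take $j=\mu$, and recall that $A_\mu\gtrsim m^{-2}D_{\nu+1}/w$ and $\rho_{\nu^+}\leq\delta_{c''}$. Then
\[
D_{\nu^++1}\sim D_{\nu^+}\rho_{\nu^+}^{\ell''-1}\gtrsim\frac{\delta^{1-\sigma}}w\,e^{\sigma(\nu^+-\mu)}m^{-2}(G/m^2)^{\ell-1}D_{\nu+1}.
\]
It remains to see that $\delta^{1-\sigma}/w\gtrsim e^{\gamma p}/m$. We have $1/w\gtrsim D_p'$. If $p\leq n_0(c')$, then $\delta^{1-\sigma}/w\gtrsim w^{-\sigma}\gtrsim e^{\sigma\gamma_0p}$ by \eqref{start}. If $p>n_0(c')$, then $m\geq1/\delta$ for small $r$, and $\delta^{1-\sigma}/w\gtrsim\delta D_p'\gtrsim e^{\gamma p}/m$. This proves \eqref{core}.

\medskip
Finally,
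\[
S_{\nu^+}=S_\nu+\sum_{\nu\leq j<\nu^+}A_j\leq\frac{S_{\nu+1}}{A_\nu}\sum_{\nu\leq j<\nu^+}A_j,
\quad\text{so}\quad
G\geq e^{-q_{\nu^+}}\frac{S_{\nu^++1}}{A_{\nu^+}}\cdot\frac{A_\nu}{S_{\nu+1}}.
\]
Inserting this in \eqref{core} gives \eqref{stepineq}.
\end{proof}

Put $H=(\theta/2-5\vep)L$, so that $0<H\leq L$.

\begin{Def}
A parameter is \emph{excluded by $c$} if, for some $n\leq N$, it is $n$-good for $c$ and the depths of the returns in $[n_0,n]$ add up to more than $H$.
\end{Def}

\begin{Lem}\label{induction}
If $|a|\leq2r$ and $a$ is excluded by no $c\in\jrit$, then $(\mathrm H_N)$ holds.
\end{Lem}

\begin{proof}
Assume $(\mathrm H_n)$ with $n<N$, and let $c$ have $z_n\in K$. We need $D_{n+1}\geq C_0e^{\gamma(n+1)}$. By \eqref{start} we may assume $n\geq n_0$. Also $\rho_n>0$, since $a$ is not excluded. We show that
\begin{equation}\label{total}
D_{n+1}\geq C_\delta\,r^\vep\,\Delta(r\Delta)^{\ell-1}e^{\gamma(n-n_0)}e^{-(\ell-1)H}.
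\end{equation}
If there is no return in $[n_0,n]$, this follows from \eqref{free1}, as $r\Delta\leq1$.

Otherwise let $\nu$ be the first one. By \eqref{start} and \eqref{free1},
\[
D_\nu\geq C_\delta\Delta e^{\gamma(\nu-n_0)},\qquad \frac{S_\nu}{D_\nu}\leq C_\delta\Big(\frac1{r\Delta}+1\Big)\leq\frac{2C_\delta}{r\Delta}.
\]
Since $D_{\nu+1}\gtrsim D_\nu\rho_\nu^{\ell-1}$, it follows that
\[
\Phi_\nu\gtrsim D_\nu\Big(\frac{D_\nu}{S_{\nu+1}}\Big)^{\ell-1}\geq C_\delta\Delta(r\Delta)^{\ell-1}e^{\gamma(\nu-n_0)}e^{-(\ell-1)q_\nu}.
\]
Apply Lemma~\ref{step} repeatedly, until its first alternative occurs. The constant in \eqref{stepineq} does not depend on $\delta$, and $m\gtrsim\log(1/\delta)$ by \eqref{spacing}. So for small $\delta$, this constant times $m^{-2\ell-1}$ is at least $e^{-\vep m/B}$. The product of these factors is at least $r^\vep$, and the depths add up to at most $H$. This proves \eqref{total}.

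By the definitions of $\theta$ and $\Delta$, we have $\Delta(r\Delta)^{\ell-1}\geq r^{-(\ell-1)\theta/2+\ell\vep}$. Also $e^{-\gamma n_0}\geq r^\vep$. Hence
\[
D_{n+1}\geq C_\delta\,r^{(\ell+2-5(\ell-1))\vep}e^{\gamma n}\geq C_\delta\,r^{-\vep}e^{\gamma n},
\]
which is enough for small $r$.
\end{proof}

\section{Large deviations and escape}\label{s:ld}

Fix $c\in\jrit$ and $a'$ with $|a'|\leq r$. Let $\QQ$ be the square of side $2r$ centred at $0$ in the $t$-plane. All squares are taken half-open, and we identify $t$ with $(t,a')$.

For $n_0\leq n\leq N$, let $\PP_n$ be the family of maximal dyadic subsquares $I\subset\QQ$ that contain an $n$-good parameter $t$ with $\diam I\leq\eta/S_n(t)$. These \emph{partition elements} are disjoint and cover the $n$-good parameters. If $n'>n$, each element of $\PP_{n'}$ lies in an element of $\PP_n$.

Let $I\in\PP_n$. By Lemma~\ref{distortion}, $D_j$ and $S_j$ vary on $I$ by a factor at most $2$ for $j\leq n$. So $q_j$ varies by at most $2$ for $j<n$. Since $S_n\geq1/r$, we have $I\neq\QQ$, and maximality gives $\diam I\sim1/S_n$. By \eqref{transv}, the maps $t\mapsto z_n$ and $t\mapsto z_n-c'(a)$, $c'\in\jrit$, have nearly constant derivative on $I$, of modulus $\sim D_n$. In particular they are injective. If $q_n\geq h\geq1$, then $\rho_n\leq2e^{-h}D_n/S_n$. Therefore, for every real $h$ and every Borel set $Z$,
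\begin{align}
\Leb\{t\in I:q_n\geq h\}&\lesssim e^{-2h}\Leb(I),\label{cond1}\\
\Leb\{t\in I:z_n\in Z\}&\lesssim(S_n/D_n)^2\Leb(Z)\Leb(I).\label{cond2}
\end{align}

\begin{Lem}\label{excluded}
The parameters in $\QQ$ excluded by $c$ have measure at most $r^{\theta-12\vep}\Leb(\QQ)$.
\end{Lem}

\begin{proof}
Fix times $n_0\leq n_1<\dots<n_k\leq N$ and integers $h_i\geq0$. Let $E$ be the set of $n_k$-good parameters with $q_{n_i}\geq h_i$ for all $i$. Let $E_i$ be the union of the elements of $\PP_{n_i}$ that meet $E$, and put $E_{k+1}=E$. Then
\[
E_{i+1}\subset\{t\in E_i:q_{n_i}\geq h_i-2\},
\]
so \eqref{cond1} gives $\Leb(E)\leq C^ke^{-2\sum h_i}\Leb(\QQ)$.

By \eqref{spacing} there are at most $\iota N$ returns up to time $N$, where $\iota\to0$ as $\delta\to0$. Taking for $h_i$ the integer parts of their depths, we see that each excluded parameter lies in a set $E$ with $k\leq\iota N$ and $\sum h_i\geq H-k$. The total relative measure of these sets is at most
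\[
\sum_{k\leq\iota N}\binom Nk\Big(\frac C{1-e^{-\vep}}\Big)^ke^{-(2-\vep)(H-k)}.
\]
For small $\delta$ this is at most $r^{-\vep}e^{-(2-\vep)H}\leq r^{\theta-12\vep}$.
\end{proof}

\begin{Lem}\label{survive}
The parameters in $\QQ$ which are excluded by no critical point, and for which the orbit of $c(a)$ stays in $K$, have measure at most $r^3\Leb(\QQ)$.
\end{Lem}

\begin{proof}
Such a parameter is $N$-good by Lemma~\ref{induction}. For $n\leq N$ we have $S_n\gtrsim D_n$, so
\[
\sum_{n_0\leq n<N}q_n=\log(S_N/S_{n_0})\geq(2k_*+4)L-O(1).
\]
The returns contribute at most $L$ to this sum. Any other time has $q_n\leq D_n/(\delta S_n)\leq C_\delta$. Say that $n$ is at \emph{large scale} if $D_n/S_n\geq r^{\beta/4}$. The times that are neither returns nor at large scale contribute $o(1)$ in total. So the times at large scale that are not returns contribute at least $2k_*L$, in bounded increments. Hence there are times $n_0\leq n_1<\dots<n_{k_*}<N$ at large scale with
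\[
S_{n_{i+1}}\geq r^{-3/2}S_{n_i}\qquad(1\leq i<k_*).
\]

Fix these times, let $E$ be the set of parameters in the statement that admit them, and define $E_i$ as in the previous proof. On an element of $\PP_{n_{i+1}}$ that meets $E$, the point $z_{n_i}$ varies by $\lesssim D_{n_i}/S_{n_{i+1}}\lesssim r^{3/2}$. So by Lemma~\ref{holder}, $z_{n_i}\in Z_{2r}$ on all of $E_{i+1}$; this also holds for $i=k_*$. By \eqref{cond2}, $\Leb(E_{i+1})\lesssim r^{\beta/2}\Leb(E_i)$. Thus $\Leb(E)\lesssim r^4\Leb(\QQ)$. There are at most $N^{k_*}$ choices of times.
\end{proof}

\section{Conclusion and proofs}

\begin{proof}[Proof of Theorem~\ref{main1}]
Critical points of $f$ in the Fatou set stay in $T$ under perturbation. So it suffices to consider the critical points near a given $c\in\jrit$. If $X$ is $\Lambda$ or $\Lambda\cap\Poly_d$, combine Proposition~\ref{growth} with Proposition~\ref{escape} for $p=1$.

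Let $X$ be $\RR_d$ or $\Poly_d$, of dimension $k$, so that $c$ may split. There is a tangent vector with $\dot f'(c)\neq0$. Choose coordinates $a=(a_1,a')$ with $\partial_{a_1}f_a'(c)\neq0$ at $a=0$. By the implicit function theorem, the equation $f_a'(c+w)=0$ is locally equivalent to $a_1=\varphi(w,a')$, where $\varphi(w,0)$ vanishes to order $\ell_c-1$.

Parametrise by $(w,a')$. In this family, $c+w$ is a holomorphic critical point. The manifold $\Lambda_*$ lifts to the family, so \eqref{active} holds with a smaller $\gamma_1$. If $|a|<r$, each critical point of $f_a$ near $c$ corresponds to a point of the polydisc
\[
\Omega=\{|w|<Cr^{1/(\ell_c-1)},\ |a'|<r\}.
\]
By Proposition~\ref{escape} with $p=1/\ell_c$, the points of $\Omega$ whose marked orbit stays in $K$ have measure $\lesssim r^\kappa r^{2/(\ell_c-1)}r^{2k-2}$. On $\Omega$, the real Jacobian of $(w,a')\mapsto(\varphi(w,a'),a')$ is
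\[
|\partial_w\varphi|^2\lesssim(|w|^{\ell_c-2}+|a'|)^2\lesssim r^{2(\ell_c-2)/(\ell_c-1)}.
\]
So the image of that set in $X$ has measure $\lesssim r^{\kappa+2k}$. Sum over $c$ and decrease $\kappa$.
\end{proof}

The lower bounds come from windows around superattracting parameters. Near Misiurewicz maps the size of such windows is classical; see J.-P.~Eckmann and H.~Epstein \cite{EE} and C.~McMullen \cite{McM}.

\begin{Lem}\label{window}
In the setting of Theorem~\ref{main2}, let $c\in\jrit$ have local degree $\ell$, let $a$ be small, and suppose that $f_a^n(v(a))=c(a)$. Let $M$ be large, and suppose that
\[
|f_b^n(x)-c(a)|\leq Mh\quad\text{whenever}\quad h=|x-v(a)|+|b-a|\leq M^{-\ell/(\ell-1)}.
\]
Then $\NN$ contains a ball around $a$ of radius $\sim M^{-\ell/(\ell-1)}$.
\end{Lem}

\begin{proof}
Let $s$ be a small constant, $R=sM^{-1/(\ell-1)}$, and $|b-a|\leq s^2M^{-\ell/(\ell-1)}$. For $z\in D(c(a),R)$ we have $|f_b(z)-v(a)|\lesssim s^2M^{-\ell/(\ell-1)}$, and hence $|f_b^{n+1}(z)-c(a)|\lesssim sR$. So $f_b^{n+1}$ maps $D(c(a),R)$ into itself. This disc lies in $K$ and contains $c(b)$, whose orbit therefore never enters $T$.
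\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Lemmas~\ref{excluded} and~\ref{survive}, summed over $c$ and integrated over $a'$, give $\psi_X(r)\lesssim r^{\theta-12\vep}$. As $\vep$ is arbitrary, the upper bound follows.

For the lower bounds, fix $c$ with $\ell_c=\ell$. Suppose that $n\to\infty$ and $r\sum_{j<n}A_j(0)\to0$. By Lemma~\ref{distortion}, every $a$ with $|a|\leq3r$ is then $n$-good, with $r\sum_{j<n}A_j(a)\to0$. By the same lemma there is a constant $s>0$ such that, for $|a'|\leq sr$,
\begin{equation}\label{cover}
t\mapsto z_n(t,a')\ \text{ is univalent on $|t|<r/2$ and covers }\ D(z_n(0),srD_n(0)).
\end{equation}
The same holds for $z_n-c(a)$, with centre $z_n(0)-c$.

\medskip
\noindent\emph{Proof of (i).}
Here $\alpha=0$ and $\Delta=r^{-1+\vep}$. Use \eqref{cover} with $n=n_0$, so that the covered disc has radius $\sim r^\vep$. There is $m_1$ such that $f^{m_1}(D(y,R_0))\supset\JJ$ for all $y\in\JJ$. Put $m=\lceil2\vep L/\chi\rceil+m_1$. By (F1) there is a point $y$ within $r^{2\vep}$ of $z_{n_0}(0)$ with $f^m(y)=c$. Fix $R_1\leq R_0$ with $\overline D(c,R_1)\subset K$, and let $W\ni y$ be the pull-back of $D(c,R_1)$ of order $m$. By (F1), $\overline W$ lies in the covered disc.

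For $z\in\overline W$, let $a(z)=(t,a')$ be the parameter given by \eqref{cover} with $z_{n_0}=z$. If $\vep$ is small, \eqref{lip} shows that $f_{a(z)}^m(z)-c(a(z))$ differs from $f^m(z)-c$ by $o(1)$ on $\overline W$. The latter function vanishes at $y$ and has modulus $R_1$ on $\partial W$. By Rouch\'e's theorem, each slice $|a'|\leq sr$ contains a parameter with $|t|<r/2$ and $z_{n_0+m}=c(a)$.

At this parameter, use Lemma~\ref{distortion} for the first $n_0$ iterates and \eqref{lip} for the last $m$. They show that Lemma~\ref{window} applies with $M=e^{\Gamma(m+1)}/r=r^{-1-O(\vep)}$, where the constant in $O(\vep)$ depends only on $\Gamma/\chi$. By Fubini's theorem,
\[
\psi_X(r)\gtrsim r^{-2}M^{-2\ell/(\ell-1)}=r^{2/(\ell-1)+O(\vep)}.
\]
Since $\theta=2/(\ell-1)$, this proves (i).

\medskip
\noindent\emph{Proof of (ii).}
By (i) we may assume $\alpha>0$. Below, $D_n$, $\rho_n$ and $A_n$ are evaluated at $a=0$. Take a sequence of times realising $\alpha$, and replace each time $n$ by the first time at which $\min_{j\leq n}\rho_j$ is attained. We obtain $n\to\infty$ with
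\[
\rho_j>\rho_n\quad(j<n),\qquad\rho_n\leq D_n^{-\alpha+o(1)}.
\]
By \eqref{free2}, with $a=0$ and $\delta_c=\rho_n$, we have $\sum_{j<n}A_j=o(A_n)$. So \eqref{cover} holds for $z_n-c(a)$ with $r=2/(sA_n)$. The covered disc has radius $2\rho_n$ and contains $0$. Thus each slice $|a'|\leq sr$ contains a parameter with $|t|<r/2$ and $z_n=c(a)$.

Since $\rho_n^{\ell-1}D_n\sim D_{n+1}\to\infty$, we have $D_n^{-\ell/(\ell-1)}=o(r)$. By Lemma~\ref{distortion}, Lemma~\ref{window} then applies with $M\sim D_n$. As $r\sim\rho_n/D_n\leq D_n^{-1-\alpha+o(1)}$, we conclude that
\[
\psi_X(r)\gtrsim r^{-2}D_n^{-2\ell/(\ell-1)}\geq r^{\theta+o(1)}
\]
along this sequence of radii.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mandel}]
Near $z^d+c$, the space $\Lambda\cap\Poly_d$ is the product of the $c$-plane and the affine group, acting by conjugation. The only attracting cycle is $\infty$, so $\NN$ corresponds to $\MM_d$. The first two assertions now follow from Theorem~\ref{main2}.

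By \cite{GSw1}, $\frac1n\log|Df^n(c)|\to\log d$ at almost every $c\in\partial\MM_d$ for harmonic measure. Such a map is Collet--Eckmann. It is also slowly recurrent, because $d\,|f^n(c)|^{d-1}=|Df^{n+1}(c)|/|Df^n(c)|=e^{o(n)}$.
\end{proof}

\end{document}
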